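\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,mathtools}

\title[Mean-field limit with Coulomb interactions]{Mean-field limit of a Cucker--Smale system with Coulomb interactions and a fixed or vanishing thermal bath}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bbp}{\mathbb P}
\newcommand{\bbq}{\mathbb Q}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}

\begin{abstract}
We derive the kinetic description of a system of agents with singular alignment and singular potential forces from its microscopic dynamics. The influence function and the force may both be as singular as the Coulomb field $|x|^{1-d}$, in any dimension $d\ge2$. Repulsive forces need no cut-off. The agents are immersed in a thermal bath whose intensity $\sigma_N$ is either fixed or vanishes at an algebraic rate. We prove propagation of chaos, with a rate, on any time interval where the kinetic solution has bounded macroscopic moments. In particular, $N$ point charges in $\bbr^3$ converge for all times to the Vlasov--Poisson--Fokker--Planck system when $\sigma_N$ is fixed, and to the Vlasov--Poisson system when $N^{-1/2}\ll\sigma_N\ll1$. Gravitational forces are covered with a softening length which, for a fixed bath, only needs to be much larger than $N^{-2}$. The proof shows that the bath hides the influence of any single agent on the others.
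\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

A large group of animals, cells or charged particles can be described through the trajectories of its members, through a distribution function on phase space, or through a few hydrodynamic fields. The passage from the first description to the second is the mean-field limit. Any hydrodynamic model obtained from a kinetic equation rests on it. The limit is well understood for regular interactions. However, the interactions of most interest are singular at short distances, and then two agents that come close can exert a very large force on each other.

To be concrete, consider the Cucker--Smale (C-S) model \cite{CS07} with an aggregation potential, a linear drag and a thermal bath:
\begin{align}\label{particle}
\begin{aligned}
dX_i&=V_i\,dt,\qquad i=1,\ldots,N,\\
dV_i&=\frac1N\sum_{j\ne i}\Big(\phi_\e(X_i-X_j)(V_j-V_i)-\nabla W_\e(X_i-X_j)\Big)dt-\gamma V_i\,dt+\sqrt{2\sigma}\,dB_i.
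\end{aligned}
\end{align}
Here the $B_i$ are independent Brownian motions in $\bbr^d$. The influence function $\phi_\e\geq 0$ and the potential $W_\e$ approach singular kernels $\phi$ and $W$ as $\e\to0$, and $\e=0$ corresponds to point particles. If $N\to\infty$, $\e\to0$ and $\sigma\to\bar\sigma\ge0$, one expects the kinetic equation
\begin{align}\label{kinetic}
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+\nabla_v\cdot\big((J-(\gamma+\lambda)v)f\big)=\bar\sigma\Delta_vf,\\
&\lambda=\phi*\rho,\qquad J=\phi*j-\nabla W*\rho,\qquad \rho=\int f\,dv,\qquad j=\int vf\,dv.
\end{aligned}
\end{align}
For $\phi=0$ and the Coulomb potential, this is the Vlasov--Poisson--Fokker--Planck (VPFP) system if $\bar\sigma>0$, and the Vlasov--Poisson (VP) system if $\bar\sigma=\gamma=0$.

Equations of this type are the starting point of the hydrodynamic limits of Poyato and Soler \cite{PS17} and of Kim, Poyato and Soler \cite{KPS21}. The latter work proposes a chain of limits from agents to fluids, with kernels that become singular, including Riesz and Newtonian potentials. When the internal variable is constant and the background fluid is at rest, its kinetic equation has the form \eqref{kinetic} with $\bar\sigma=0$. The first link of the chain, from agents to the kinetic equation, is left formal there.

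Let us recall what is known about this link. Regular forces are treated in \cite{BH77,D79,S91}, and regular alignment in \cite{BCC11,HL09}. Jabin and Wang \cite{JW16} covered bounded forces. Without any cut-off, Hauray and Jabin \cite{HJ15} reached forces of size $|x|^{-\alpha}$ with $\alpha<1$, and Bresch, Duerinckx and Jabin \cite{BDJ24} reached locally square integrable forces, which means $\alpha<3/2$ in three dimensions. The three-dimensional Coulomb force has $\alpha=2$. It has been treated for monokinetic data by Duerinckx and Serfaty \cite{S20}, and for general data after truncation. The cut-off radius is slightly larger than $N^{-1/3}$ in \cite{LP17} and slightly larger than $N^{-5/12}$ in \cite{FP25}. See \cite{CCS19,HLP20} for truncated forces with noise. The closest result to ours is due to Bresch, Jabin and Soler \cite{BJS25}. Using weighted estimates on the BBGKY hierarchy, they derived the repulsive VPFP system for short times in two dimensions, and obtained a partial result in three. For singular alignment, local well-posedness of the kinetic equation was proved in \cite{CCH14}. Mean-field limits are known for $\phi=|x|^{-\alpha}$ with $\alpha<1/2$ along subsequences \cite{MP18}, with a cut-off \cite{HKPZ19}, and for a matrix-valued variant \cite{PP22}.

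In this paper we prove the mean-field limit when $\phi$ and $\nabla W$ are both as singular as $|x|^{1-d}$. Let $\bar Z_1$ be the trajectory driven by the solution of \eqref{kinetic}, with the same initial state and the same Brownian motion as $Z_1=(X_1,V_1)$. For $d=3$ and a repulsive singularity, Theorem \ref{T-main} reads
\begin{equation}\label{intro-estimate}
\E\Big[1\wedge\sup_{t\le T}|Z_1(t)-\bar Z_1(t)|\Big]\le C\Big(\e+|\sigma-\bar\sigma|+\frac1{\sigma\sqrt N}\Big)^c .
\end{equation}
There is no lower bound on $\e$, and $\e=0$ is allowed for the Coulomb potential. The time $T$ is limited only by the regularity of $f$. Consequently, point charges in $\bbr^3$ converge for all times to the VPFP system if $\sigma$ is fixed, and to the VP system if $N^{-1/2}\ll\sigma\ll1$. To our knowledge, neither statement was known. We do not treat $\sigma=0$: the derivation of the three-dimensional VP system from purely Newtonian point charges is not settled here.

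The idea is to compare agent $1$ with a test agent, which feels the others but does not act on them. Given the trajectories of the others, a test agent has a bounded density, however singular their configuration is. It therefore feels errors in the force field only through their $L^1$ norm, and in that norm the Coulomb field depends almost Lipschitz continuously on the positions of the charges. It remains to justify the comparison. We do not try to show that agent $1$ perturbs the other trajectories only slightly. We show that the bath makes this perturbation statistically invisible, unless a close encounter occurs, and that close encounters are rare for a test agent.

Several ingredients have precedents. Removing finitely many particles by a Girsanov transform goes back to Jabir, Talay and Toma\v sevi\'c \cite{JTT18}, see also \cite{T23}. Those works need exponential moments of the removed interaction. We only remove the action of one agent on the rest, we stop before a close encounter, and we work in total variation. Trading a Lipschitz bound on a field for a bound on the compression of its flow is the principle behind \cite{CDL08}. The coupling is that of \cite{S91}, and the unequal weights for position and velocity come from \cite{LP17}.

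The paper is organized as follows. Section \ref{sec:2} contains the hypotheses and the scaling parameters. In Section \ref{sec:3} we prove the non-concentration of a tagged agent and the moment estimates, and we deduce the mean-field limit. Section \ref{sec:4} applies it to Coulomb, Newtonian and singular C-S interactions. Appendix \ref{app} collects two elementary estimates.

\medskip
\noindent{\bf Notation.}

\noindent$\bullet$ {\it Variables}: We write $z=(x,v)$, $X_{ij}=X_i-X_j$, $V_{ij}=V_i-V_j$ and $B_i^*=\sup_{t\le T}|B_i(t)|$.

\noindent$\bullet$ {\it Norms}: $\|\cdot\|_*$ is the norm of $L^1(\bbr^d)+L^\infty(\bbr^d)$. Thus $\int|\psi g|\le C\|\psi\|_*$ whenever $g$ is bounded in $L^1\cap L^\infty$. The bounded Lipschitz distance is denoted by $d_{BL}$. We set $\omega(s)=s\log(e/s)$ for $s\le1$ and $\omega(s)=1$ for $s\ge1$.

\noindent$\bullet$ {\it Constants}: $C$ and $c$ are positive, may change from line to line, and depend only on $d$, $T$ and the constant $C_0$ below. We write $a\lesssim b$ for $a\le Cb$.

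\section{Microscopic and kinetic descriptions and scaling}\label{sec:2}

Throughout, $d\ge2$, $T>0$ and $C_0\ge1$ are fixed, $\gamma,\bar\sigma\in[0,C_0]$ and $\sigma\in(0,C_0]$.

\subsection{Singular kernels and their scaled versions}

For $\e\in[0,1]$, let $\phi_\e\ge0$ and $W_\e$ be even functions, with $\phi_0=\phi$ and $W_0=W$. Set $k_\e=(\phi_\e,\nabla W_\e)$. We assume that $k_\e$ is of class $C^1$, except at the origin when $\e=0$, and that
\begin{align}\label{H-kernel}
\begin{aligned}
|\nabla^mk_\e(x)|&\le C_0\big(1+(\e+|x|)^{1-d-m}\big),&&m=0,1,\\
|k_\e(x)-k_0(x)|&\le C_0\,\e\,(1+|x|^{-d}),&&|x|\ge\e.
\end{aligned}
\end{align}
We distinguish two regimes, and always assume that one of them holds.

\medskip
$\bullet$ {\bf (R) Repulsive singularity, with alignment.} For all $\e\in[0,1]$ and $x,y\neq0$,
\begin{equation}\label{H-rep}
W_\e(y)-W_\e(x)\le C_0\big(|x-y|+(1\wedge|x-y|)\,|y|^{1-d}\big).
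\end{equation}

$\bullet$ {\bf (A) Arbitrary sign, without alignment.} We have $\phi_\e\equiv0$, and there is no further condition on $W_\e$.

\begin{remark}[Admissible potentials]\label{R-kernels}
Under \eqref{H-kernel}, condition \eqref{H-rep} holds, with a larger constant, if $W_\e$ is a radially non-increasing function plus a uniformly Lipschitz one. Indeed, the left-hand side is then at most $C\int_{|y|}^{|y|+|x-y|}(1+s^{1-d})\,ds+C|x-y|$. This covers the repulsive Coulomb potential in every dimension and all milder repulsive Riesz potentials. By concavity, \eqref{H-rep} also holds for the attractive potentials $(\e^2+|x|^2)^{p/2}$ with $0<p\le1$.
\end{remark}

\subsection{The kinetic equation and the nonlinear process}

The initial states $Z_i(0)$ are independent of each other and of the Brownian motions. Their common density $f_0$ satisfies
\begin{equation}\label{H-data}
f_0(x,v)\le C_0e^{-|v|^2/C_0},\qquad\int\big(|x|+e^{|v|^2/C_0}\big)f_0\,dz\le C_0 .
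\end{equation}
Let $f$ be a narrowly continuous curve of probability densities that solves \eqref{kinetic} on $[0,T]$ in the sense of distributions, with $f(0)=f_0$ and
\begin{equation}\label{H-solution}
\sup_{t\le T}\Big\|\int(1+|v|^2)f(t,\cdot,v)\,dv\Big\|_{L^1\cap L^\infty}\le C_0.
\end{equation}
By Lemma \ref{L-kernel}, the fields are bounded and log-Lipschitz:
\begin{equation}\label{log-lip}
|(\lambda,J)(t,x)|\lesssim1,\qquad|(\lambda,J)(t,x)-(\lambda,J)(t,y)|\lesssim\omega(|x-y|).
\end{equation}
By Osgood's criterion, the equation
\begin{equation}\label{nonlinear}
d\bar X_i=\bar V_i\,dt,\qquad d\bar V_i=\big(J(t,\bar X_i)-(\gamma+\lambda(t,\bar X_i))\bar V_i\big)dt+\sqrt{2\bar\sigma}\,dB_i
\end{equation}
has a pathwise unique solution with $\bar Z_i(0)=Z_i(0)$. The superposition principle \cite{Tr16} states that a narrowly continuous probability solution of a Fokker--Planck equation, whose coefficients are integrable against it, gives the time marginals of a solution of the associated martingale problem. Hence the $\bar Z_i(t)$ are independent with law $f(t)$. Moreover, \eqref{log-lip} gives
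\begin{equation}\label{Vbar}
\bar V_i^*:=\sup_{t\le T}|\bar V_i(t)|\le|V_i(0)|+C(1+B_i^*),\qquad\text{so that}\qquad\E e^{c(\bar V_i^*)^2}\le C.
\end{equation}

\subsection{Scaling parameters}

For $r\in(0,1]$, put $I(r)=1+\int_r^1s^{1-d}\,ds$. Define
\begin{equation}\label{chi}
U:=\begin{cases}1&\text{in regime (R)},\\I(\e)^{1/2}&\text{in regime (A)},\end{cases}
\qquad \ell:=(NU)^{-\frac1{d-1}},\qquad\chi:=\frac{I(\ell)}{\sigma N}.
\end{equation}
Here $U$ bounds the mean speed of the agents, and $\ell$ is the distance of closest approach expected for a typical agent at that speed. The number $\chi$ compares the action of one agent on all the others with the intensity of the bath. In three dimensions $I(r)=1/r$, and therefore
\begin{equation}\label{chi3}
\chi=\frac1{\sigma N^{1/2}}\ \text{ in regime (R)},\qquad\chi=\frac1{\sigma N^{1/2}\e^{1/4}}\ \text{ in regime (A)}.
\end{equation}
The small parameter of the problem and the associated logarithmic scales are
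\[
\delta:=\e+|\sigma-\bar\sigma|+\chi,\qquad L:=\log\frac1\delta,\qquad R:=L^{2/3},\qquad\Lambda:=(RL)^{1/2}=L^{5/6}.
\]
Our final estimate is trivial unless $\delta$ is small, so we assume that it is. We shall use that $1/N\lesssim\delta$, that powers of $L$ can be absorbed into $\delta^c$ by decreasing $c$, and that
\begin{equation}\label{tails}
\omega(s)\lesssim(1\wedge Ls)+L\delta,\qquad\E\big[(1+(\bar V_1^*)^2)\one_{\bar V_1^*>R}\big]\lesssim\delta.
\end{equation}

\section{Mean-field limit}\label{sec:3}

Until the last step of the proof of Theorem \ref{T-main}, we take $\e>0$. Then the coefficients of \eqref{particle} are locally Lipschitz with linear growth. The system has a unique strong solution, and its velocities have finite moments of all orders.

\subsection{Hierarchy of subsystems}

Let $N_0=N-\lfloor\sqrt N\rfloor$. For $N_0\le n\le N$, let $(Z_1^n,\ldots,Z_n^n)$ solve \eqref{particle} with only the first $n$ agents present, \emph{keeping the factor $1/N$}. The pairs $(Z_i^n,\bar Z_i)$, $i\le n$, are exchangeable. This subsystem generates the fields
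\[
\lambda_n(t,x)=\frac1N\sum_{i=1}^n\phi_\e(x-X_i^n),\qquad J_n(t,x)=\frac1N\sum_{i=1}^n\big(\phi_\e(x-X_i^n)V_i^n-\nabla W_\e(x-X_i^n)\big).
\]
We measure the error in three ways:
\begin{align*}
G_n(t)&:=\E\Big[1\wedge\sup_{s\le t}\big(\Lambda|X_1^n-\bar X_1|+|V_1^n-\bar V_1|\big)(s)\Big],\\
m_n(t)&:=\sup_{s\le t}\E|V_1^n(s)-\bar V_1(s)|,\\
e_n(t)&:=\E\|(\lambda_n,J_n)(t)-(\lambda,J)(t)\|_* .
\end{align*}
We will bound $G_n$ by $e_{n-1}$, then $e_n$ by $G_n$ and $m_n$, and $m_n$ by $G_n$. We drop the superscript $n$ when it is fixed. Since $L\ge\Lambda$, we have
\begin{equation}\label{xi-G}
\E\big[1\wedge L|X_1(t)-\bar X_1(t)|\big]\le\frac L\Lambda G_n(t).
\end{equation}

\begin{lemma}[Kinetic energy]\label{L-energy}
For $N_0\le n\le N$ and $t\le T$, we have $\E|V_1^n(t)|^2\lesssim U^2$.
\end{lemma}

\begin{proof}
Let $\kappa=(n-1)/N$. It\^o's formula and exchangeability give
\begin{multline}\label{energy}
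\frac12\E|V_1(t)|^2+\frac\kappa2\E\big[W_\e(X_{12}(t))-W_\e(X_{12}(0))\big]\\
+\int_0^t\E\Big[\gamma|V_1|^2+\frac\kappa2\phi_\e(X_{12})|V_{12}|^2\Big]ds=\frac12\E|V_1(0)|^2+d\,\sigma t.
\end{multline}
In regime (R) we use \eqref{H-rep} and $\E|X_{12}(0)|^{1-d}\lesssim1$. In regime (A), integrating \eqref{H-kernel} along a segment gives $|W_\e(x)-W_\e(y)|\lesssim I(\e)+|x-y|$. In both cases $\E|V_1(t)|^2\lesssim U^2+\int_0^t\E|V_1|\,ds$, and Gr\"onwall's lemma concludes.
\end{proof}

\subsection{Non-concentration of a tagged agent}

Fix $N_0<n\le N$. We consider two laws on the space of continuous paths $(Z_1,\ldots,Z_n)$ over $[0,T]$, with its canonical filtration $\mathcal F_t$. The first, $\bbp$, is the law of the subsystem with $n$ agents. The second, $\bbq$, is the law of the same system after deleting the term $j=1$ from the equations of the agents $2,\ldots,n$.

Write $Y=(Z_2,\ldots,Z_n)$, and let $(\lambda^Y,J^Y)$ be the fields generated by these $n-1$ agents. Under both laws, agent $1$ obeys
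\begin{equation}\label{tagged}
dX_1=V_1\,dt,\qquad dV_1=\big(J^Y(t,X_1)-(\gamma+\lambda^Y(t,X_1))V_1\big)dt+\sqrt{2\sigma}\,dB_1.
\end{equation}
Hence $B_1$, and with it $\bar Z_1$, is the same adapted functional of the paths under $\bbp$ and under $\bbq$. Under $\bbq$, the process $Y$ is a copy of the subsystem with $n-1$ agents, and $Y$, $B_1$, $Z_1(0)$ are independent. Define
\[
a(t):=(1+|V_1(t)|)\,\big|(\lambda^Y,J^Y)-(\lambda,J)\big|(t,X_1(t)),\qquad\tau:=T\wedge\inf\Big\{t:\int_0^ta(s)\,ds\ge1\Big\}.
\]

\begin{lemma}[Conditional density bound]\label{L-density}
For $t\le T$ and every Borel function $\psi\ge0$ on $\bbr^d$, which may depend measurably on $Y$,
\[
\E_\bbq\big[(1+|V_1(t)|^2)\,\psi(X_1(t))\,\one_{t\le\tau}\,\big|\,Y\big]\lesssim\|\psi\|_* .
\]
\end{lemma}

\begin{proof}
Condition on $Y$ and $B_1$. Then $Z_1(0)$ still has law $f_0$, and \eqref{tagged} is an ordinary differential equation for $(X_1,V_1-\sqrt{2\sigma}B_1)$. The map $Z_1(0)\mapsto Z_1(t)$ is a $C^1$ diffeomorphism with Jacobian
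\[
\exp\Big(-d\int_0^t\big(\gamma+\lambda^Y(s,X_1(s))\big)ds\Big).
\]
If $t\le\tau$, then $\int_0^t(\lambda^Y+|J^Y|)(s,X_1(s))\,ds\lesssim1$ by \eqref{log-lip}. On this event the Jacobian is at least $c$. Since $\gamma+\lambda^Y\geq 0$, we also have
\begin{equation}\label{V-tagged}
|V_1(t)|\le|V_1(0)|+C(1+B_1^*).
\end{equation}
By \eqref{H-data}, the conditional law of $Z_1(t)$ restricted to $\{t\le\tau\}$ has a density bounded by
\[
C\exp\Big(-c\big(|v|-C(1+B_1^*)\big)_+^2\Big).
\]
Its integral against $(1+|v|^2)\,dv$ is at most $C(1+B_1^*)^{d+2}$. Averaging over $B_1$ gives the claim with $\|\psi\|_{L^1}$ on the right. The claim with $\|\psi\|_{L^\infty}$ follows from \eqref{V-tagged}.
\end{proof}

The next lemma is the only place where the bath is used.

\begin{lemma}[The bath hides one agent]\label{L-cavity}
If $\Phi$ is $\mathcal F_\tau$-measurable and $0\le\Phi\le1$, then
\[
\E_\bbp\Phi\le\E_\bbq\Phi+C\chi^{1/4}.
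\]
\end{lemma}

\begin{proof}
Let $b:=\ell\,\chi^{\frac1{2(d-1)}}$. By \eqref{chi},
\begin{equation}\label{b}
NUb^{d-1}=\chi^{1/2},\qquad\frac{I(b)}{\sigma N}\lesssim\Big(\frac\ell b\Big)^{d-1}\frac{I(\ell)}{\sigma N}=\chi^{1/2}.
\end{equation}
The two systems differ by the drift $\sqrt{2\sigma}\,h_j$ in the equation for $V_j$, where
\[
h_j:=\frac1{\sqrt{2\sigma}\,N}\big(\phi_\e(X_{j1})(V_1-V_j)-\nabla W_\e(X_{j1})\big),\qquad j=2,\ldots,n.
\]
Let $\vartheta$ be the minimum of $\tau$, of the first time at which $\min_{j\geq2}|X_{1j}|\le b$, and of the first time at which $\int_0^t\sum_j|h_j|^2ds\ge1$.

\medskip
$\bullet$ {\sc Step 1}. Close encounters under $\bbq$.
Following a Lipschitz cut-off function of $|X_{1j}|/b$ along the trajectory, we find
\[
\one_{\{\min_{t\le\tau}|X_{1j}(t)|\le b\}}\le\one_{\{|X_{1j}(0)|\le2b\}}+\frac1b\int_0^\tau(|V_1|+|V_j|)\,\one_{\{|X_{1j}|\le2b\}}\,dt .
\]
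Apply Lemma \ref{L-density} with $\psi(x)=(1+|V_j(t)|)\one_{\{|x-X_j(t)|\le2b\}}$, and then Lemma \ref{L-energy} to $Y$. The right-hand side has expectation at most $CUb^{d-1}$. Summing over $j$ and using \eqref{b}, we get
\begin{equation}\label{hit}
\bbq\Big(\min_{j\geq2}\min_{t\le\tau}|X_{1j}(t)|\le b\Big)\lesssim\chi^{1/2}.
\end{equation}

$\bullet$ {\sc Step 2}. Cost of the deleted drift.
For $t<\vartheta$,
\[
|h_j|^2\lesssim\frac1{\sigma N^2}\big(1+|X_{1j}|^{1-d}\big)^2\one_{\{|X_{1j}|\ge b\}}(1+|V_1|^2)(1+|V_j|^2).
\]
In regime (A) the two velocity factors are absent, and in regime (R) we have $\E_\bbq|V_j|^2\lesssim1$. Also, $\|(1+|x|^{1-d})^2\one_{|x|\ge b}\|_*\lesssim I(b)$. Lemma \ref{L-density} and \eqref{b} yield
\begin{equation}\label{cost}
\E_\bbq\int_0^\vartheta\sum_j|h_j|^2\,dt\lesssim\frac{I(b)}{\sigma N}\lesssim\chi^{1/2}.
\end{equation}
Together with \eqref{hit} and Markov's inequality, this gives $\bbq(\vartheta<\tau)\lesssim\chi^{1/2}$.

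\medskip
$\bullet$ {\sc Step 3}. Change of measure.
Since $\int_0^\vartheta\sum_j|h_j|^2dt\le1$, Girsanov's theorem applies up to time $\vartheta$. By uniqueness for \eqref{particle}, on $\mathcal F_\vartheta$ we have
\[
\frac{d\bbp}{d\bbq}=\exp\Big(\sum_j\int_0^\vartheta h_j\cdot dB_j-\frac12\int_0^\vartheta\sum_j|h_j|^2dt\Big),
\]
where the $B_j$ are the Brownian motions of the system with law $\bbq$. Thus the relative entropy of $\bbq$ with respect to $\bbp$ on $\mathcal F_\vartheta$ is half of the left-hand side of \eqref{cost}. By Pinsker's inequality, the two laws are at total variation distance at most $C\chi^{1/4}$ on $\mathcal F_\vartheta$.

The variable $\Phi'=\Phi\one_{\vartheta=\tau}+\one_{\vartheta<\tau}$ is $\mathcal F_\vartheta$-measurable, and $\Phi\le\Phi'\le1$. Therefore
\[
\E_\bbp\Phi\le\E_\bbq\Phi'+C\chi^{1/4}\le\E_\bbq\Phi+\bbq(\vartheta<\tau)+C\chi^{1/4},
\]
which proves the lemma.
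\end{proof}

\begin{corollary}[Deviation of a tagged agent]\label{C-tagged}
There is a constant $C_1$ such that, for $N_0<n\le N$ and $t\le T$,
\[
G_n(t)\le C_1\int_0^te^{C_1\Lambda(t-s)}e_{n-1}(s)\,ds+C_1e^{C_1\Lambda t}\delta^{1/4}.
\]
\end{corollary}

\begin{proof}
Let $D=\Lambda|X_1-\bar X_1|+|V_1-\bar V_1|$. The drift in \eqref{tagged} minus the drift in \eqref{nonlinear} equals
\begin{multline*}
\big[(J^Y-J)(X_1)-(\lambda^Y-\lambda)(X_1)V_1\big]\\
+\big[J(X_1)-J(\bar X_1)-(\lambda(X_1)-\lambda(\bar X_1))\bar V_1-(\gamma+\lambda(X_1))(V_1-\bar V_1)\big].
\end{multline*}
The first bracket is bounded by $a$. On $\{\bar V_1^*\le R\}$, \eqref{log-lip} and \eqref{tails} bound the second by
\[
C\big(RL|X_1-\bar X_1|+RL\delta+|V_1-\bar V_1|\big)\lesssim\Lambda D+\delta^{1/2}.
\]
The noise terms differ by at most $C\delta^{1/2}B_1^*$. On this event, Gr\"onwall's lemma gives
\[
\sup_{s\le t}D(s)\le\int_0^te^{C\Lambda(t-s)}a(s)\,ds+Ce^{C\Lambda t}\delta^{1/2}(1+B_1^*).
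\]
Now take $\Phi=\one_{\tau<t}+\one_{\tau\ge t}\,(1\wedge\sup_{s\le t}D(s))$. It is $\mathcal F_\tau$-measurable, and $G_n(t)\le\E_\bbp\Phi$. Since $\int_0^\tau a\,ds=1$ on $\{\tau<t\}$,
\[
\Phi\le\int_0^te^{C\Lambda(t-s)}a(s)\one_{s\le\tau}\,ds+Ce^{C\Lambda t}\delta^{1/2}(1+B_1^*)+\one_{\bar V_1^*>R}.
\]
Lemma \ref{L-density} with $\psi=|(\lambda^Y,J^Y)-(\lambda,J)|(s,\cdot)$ gives $\E_\bbq[a(s)\one_{s\le\tau}]\lesssim e_{n-1}(s)$. We conclude by \eqref{tails} and Lemma \ref{L-cavity}.
\end{proof}

\subsection{Moment estimates}

The quantity $G_n$ does not see how fast the exceptional agents move. This matters because the alignment force is linear in the velocities. The energy balance shows that these agents carry little momentum.

\begin{lemma}[Velocity error]\label{L-momentum}
In regime {\rm(R)}, we have $m_n(t)\lesssim\Lambda G_n(t)+\delta^c$ for $N_0\le n\le N$ and $t\le T$.
\end{lemma}

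\begin{proof}
Write $G=G_n(t)$ and $m=m_n(t)$. All the estimates below hold at every time $s\le t$. Set $x_i=|X_i-\bar X_i|$ and $w_i=|V_i-\bar V_i|$. By Lemma \ref{L-energy} and \eqref{Vbar}, these variables are bounded in $L^2$. Moreover $\E x_i\le Tm$ and $\E w_i\le m$.

\medskip
$\bullet$ {\sc Step 1}. An averaging inequality.
Let $r=\delta^{1/(8d)}$ and
\[
\psi(y):=\big(1+|y|^{1-d}+L^{-1}|y|^{-d}\big)\one_{|y|\ge r},\qquad\text{so that}\qquad\|\psi\|_*\lesssim1,\quad\psi\lesssim r^{-d}.
\]
If $\xi\ge0$ is a function of $(Z_1,\bar Z_1)$ with $\E\xi^2\lesssim1$, then
\begin{equation}\label{averaging}
\E[\xi\,\psi(\bar X_{12})]\lesssim\E\xi+\delta^c.
\end{equation}
Indeed, by exchangeability we may replace $\psi(\bar X_{12})$ by $\frac1{n-1}\sum_{j\ge2}\psi(\bar X_{1j})$. Given $\bar X_1$, this average has mean at most $C$ and variance at most $Cr^{-2d}/N\lesssim\delta^{3/4}$. The Cauchy--Schwarz inequality gives \eqref{averaging}. The same holds with the indices $1$ and $2$ exchanged.

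\medskip
$\bullet$ {\sc Step 2}. Difference of the energies.
The independent processes $\bar Z_1,\bar Z_2$ satisfy \eqref{energy} up to an error bounded by
\[
C\big(\|k_0-\kappa k_\e\|_*+|\sigma-\bar\sigma|\big)\lesssim\delta^c .
\]
This follows from It\^o's formula, \eqref{H-solution}, Lemma \ref{L-kernel} and $1-\kappa\lesssim N^{-1/2}$. Subtract the two balances, and use the identity $|V_1|^2-|\bar V_1|^2=w_1^2+2\bar V_1\cdot(V_1-\bar V_1)$. We obtain
\begin{equation}\label{w2}
\sup_{s\le t}\E w_1^2\lesssim\sup_{s\le t}\big(\mathcal I_1+(\mathcal I_2)_++(\mathcal I_3)_+\big)+\delta^c,
\end{equation}
where
\begin{gather*}
\mathcal I_1=\E[|\bar V_1|w_1],\qquad\mathcal I_2=\E[W_\e(\bar X_{12})-W_\e(X_{12})],\\
\mathcal I_3=\E\big[\phi_\e(\bar X_{12})|\bar V_{12}|^2-\phi_\e(X_{12})|V_{12}|^2\big].
\end{gather*}

$\diamond$ {\sc Estimate of $\mathcal I_1$}: By \eqref{tails}, $\mathcal I_1\le Rm+C\delta^{1/2}$.

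\smallskip
$\diamond$ {\sc Estimate of $\mathcal I_2$}: By \eqref{H-rep}, the integrand is at most
\[
C(x_1+x_2)\big(1+\psi(\bar X_{12})\big)+C|\bar X_{12}|^{1-d}\one_{|\bar X_{12}|<r}.
\]
The last term has expectation at most $Cr$. By \eqref{averaging}, $\mathcal I_2\lesssim m+\delta^c$.

\smallskip
$\diamond$ {\sc Estimate of $\mathcal I_3$}: On the event where $|\bar X_{12}|<r$ or $\max(|\bar V_1|,|\bar V_2|)>R$, we discard the negative term. By \eqref{H-solution} and \eqref{tails}, this event contributes at most $C(r+\delta)$. On its complement, the integrand is at most
\[
\big(\phi_\e(\bar X_{12})-\phi_\e(X_{12})\big)_+|\bar V_{12}|^2+2\phi_\e(\bar X_{12})|\bar V_{12}|(w_1+w_2).
\]
Since $\phi_\e\ge0$, considering separately $|x-y|\le|y|/2$ and $|x-y|>|y|/2$ gives
\[
(\phi_\e(y)-\phi_\e(x))_+\lesssim\min\big\{|x-y|(1+|y|^{-d}),\,1+|y|^{1-d}\big\}.
\]
Hence, with $\xi_i=1\wedge Lx_i$, the integrand is at most
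\[
C\big(R^2(\xi_1+\xi_2)+R(w_1+w_2)\big)\psi(\bar X_{12}).
\]
By \eqref{averaging}, \eqref{xi-G} and $R^2L/\Lambda\le\Lambda^2$, we get $\mathcal I_3\lesssim\Lambda^2G+Rm+\delta^c$.

\medskip
$\bullet$ {\sc Step 3}. Conclusion.
By \eqref{w2}, $\E w_1^2\lesssim Rm+\Lambda^2G+\delta^c$. Both $\E[w_1\one_{w_1\le1}]$ and the probability of $\{w_1>1\}$ are at most $G$. Therefore
\[
m\le G+\Big(G\sup_{s\le t}\E w_1^2\Big)^{1/2}\lesssim(RGm)^{1/2}+\Lambda G+\delta^c .
\]
Young's inequality and $R\le\Lambda$ finish the proof.
\end{proof}

\begin{corollary}[Field error]\label{C-field}
In both regimes, $e_n(t)\lesssim\Lambda G_n(t)+\delta^c$ for $N_0\le n\le N$ and $t\le T$.
\end{corollary}

\begin{proof}
Let $(\bar\lambda_n,\bar J_n)$ be defined as $(\lambda_n,J_n)$, with $\bar Z_i$ in place of $Z_i^n$. Lemma \ref{L-LLN} gives $\E\|(\bar\lambda_n,\bar J_n)-(\lambda,J)\|_*\lesssim\delta^c$. By Lemma \ref{L-kernel} and the triangle inequality,
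\[
\E\|(\lambda_n,J_n)-(\bar\lambda_n,\bar J_n)\|_*\lesssim\E\big[(1+|\bar V_1|)\,\omega(|X_1-\bar X_1|)\big]+\|\phi_\e\|_*\,m_n(t).
\]
By \eqref{tails} and \eqref{xi-G}, the first term is at most $C(RL/\Lambda)G_n+C\delta^c$, and $RL/\Lambda=\Lambda$. The second term vanishes in regime (A), and Lemma \ref{L-momentum} bounds it in regime (R).
\end{proof}

\subsection{Mean-field limit of \eqref{particle}}

We can now state and prove the main result.

\begin{theorem}\label{T-main}
Let $d\ge2$. Assume that the kernels satisfy \eqref{H-kernel} and belong to regime {\rm(R)} or {\rm(A)}. Let $f_0$ satisfy \eqref{H-data}, and let $f$ solve \eqref{kinetic} on $[0,T]$ with the bound \eqref{H-solution}. There are $C,c>0$, depending only on $d$, $T$ and $C_0$, such that for all $N\ge2$, $\e\in(0,1]$ and $\sigma\in(0,C_0]$ the solution of \eqref{particle} satisfies
\begin{equation}\label{main}
\E\Big[1\wedge\sup_{t\le T}|Z_1(t)-\bar Z_1(t)|\Big]+\sup_{t\le T}\E\,d_{BL}\Big(\frac1N\sum_{i=1}^N\delta_{Z_i(t)},f(t)\Big)\le C\big(\e+|\sigma-\bar\sigma|+\chi\big)^c,
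\end{equation}
where $\chi$ is given by \eqref{chi}.

In regime {\rm(R)}, suppose in addition that $W(x)\to+\infty$ as $x\to0$. Then \eqref{particle} with $\e=0$ has a unique global solution, which almost surely has no collisions, and \eqref{main} holds for $\e=0$.
\end{theorem}

By exchangeability, \eqref{main} implies that any fixed number of trajectories converge jointly to independent copies of the nonlinear process whenever the right-hand side tends to zero.

\begin{proof}
$\bullet$ {\sc Step 1}. Closing the hierarchy.
Let $\e>0$ and define
\[
g(t):=\max_{N_0\le n\le N}2^{n-N}e^{-C_1\Lambda t}G_n(t).
\]
The term $n=N_0$ is at most $2^{-\lfloor\sqrt N\rfloor}\lesssim\delta$. For $n>N_0$, we insert Corollary \ref{C-field}, at level $n-1$, into Corollary \ref{C-tagged}. This gives
\[
g(t)\le C\delta^c+C\Lambda\int_0^tg(s)\,ds,\qquad\text{hence}\qquad G_N(T)\le C\delta^ce^{C\Lambda}.
\]
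Since $\Lambda=(\log\frac1\delta)^{5/6}$, we have $e^{C\Lambda}\lesssim\delta^{-c/2}$. This bounds the first term in \eqref{main}.

The expected bounded Lipschitz distance between the empirical measures of the $Z_i(t)$ and of the $\bar Z_i(t)$ is at most $CG_N(T)$. Together with \eqref{dBL}, this bounds the second term.

\medskip
$\bullet$ {\sc Step 2}. Point particles.
Let $\e=0$. The initial positions are almost surely distinct, so there is a unique solution up to the first collision or explosion. By \eqref{H-rep}, $W(x)\ge-C(1+|x|)$. For a large constant $M$, the function
\[
H=\frac12\sum_i|v_i|^2+\frac1{2N}\sum_{i\ne j}W(x_i-x_j)+M\sum_i(1+|x_i|^2)
\]
is therefore positive, and it tends to infinity at collisions and at infinity. Alignment and drag dissipate energy, so the generator maps $H$ to a function bounded above by a constant multiple of $H$. By the usual stopping argument, the solution is global and has no collisions.

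Fix $N$ and $\sigma$. Almost surely, the path on $[0,T]$ stays in a compact set of collision-free configurations. Near this set the coefficients are Lipschitz uniformly in $\e$, and they converge uniformly as $\e\to0$, by \eqref{H-kernel}. Hence the solutions with $\e>0$ converge almost surely, uniformly on $[0,T]$, to the solution with $\e=0$. In regime (R), $\chi$ does not depend on $\e$. We pass to the limit in \eqref{main} by dominated convergence.
\end{proof}

\section{Coulomb, Newtonian and singular alignment interactions}\label{sec:4}

\subsection{Plasmas and gravitation in three dimensions}

For the Poisson kernel, \eqref{H-solution} holds on every finite interval, so the mean-field limit is global in time.

\begin{corollary}[Derivation of the VPFP and VP systems]\label{C-VP}
Let $d=3$ and $\phi=0$, and let $f_0\in C_c^\infty(\bbr^6)$ be a probability density. In each of the following cases, the left-hand side of \eqref{main} tends to zero as $N\to\infty$, for every $T>0$.
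\begin{enumerate}
\item {\bf(Point charges, fixed bath)} $W=\frac1{4\pi|x|}$, $\e=0$, $\gamma\ge0$ and $\sigma=\bar\sigma>0$. The limit solves the VPFP system, and the error is $O(N^{-c})$.
\item {\bf(Point charges, vanishing bath)} $W=\frac1{4\pi|x|}$, $\e=0$, $\gamma=\bar\sigma=0$, $\sigma_N\to0$ and $\sigma_N\sqrt N\to\infty$. The limit solves the VP system.
\item {\bf(Gravitation)} $W_\e=-\frac1{4\pi}(\e^2+|x|^2)^{-1/2}$, with $\e_N\to0$, $\sigma_N\to\bar\sigma$ and $\sigma_N^4N^2\e_N\to\infty$, and with $\gamma=0$ if $\bar\sigma=0$. The limit solves the gravitational VPFP system if $\bar\sigma>0$, and the gravitational VP system if $\bar\sigma=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The kernels $\pm\frac1{4\pi}(\e^2+|x|^2)^{-1/2}$ satisfy \eqref{H-kernel}. The positive one is in regime (R) by Remark \ref{R-kernels}, and the negative one is in regime (A). By \eqref{chi3}, it only remains to check \eqref{H-solution}.

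If $\bar\sigma=\gamma=0$, Pfaffelmoser's theorem \cite{P92} gives, for either sign, a global classical solution whose support is bounded on bounded time intervals. This implies \eqref{H-solution}.

If $\bar\sigma>0$, we use Bouchut's theorem \cite{B93}. For either sign, and for non-negative data in $L^1\cap L^\infty$ with a finite velocity moment of order larger than $6$, it gives a global solution whose force field is bounded on $[0,T]\times\bbr^3$ for every $T$. With a bounded field, $Me^{Mt}(1+|v|^2)^{-3}$ is a supersolution of \eqref{kinetic} for large $M$, and so it dominates $f$. This gives the $L^\infty$ bound in \eqref{H-solution}. The $L^1$ bound follows from the equation for the second velocity moment.
\end{proof}

\subsection{Singular influence functions}

Up to normalizing constants, the scaled kernels of \cite{KPS21} are
\[
\phi_\e(x)=(\e^2+|x|^2)^{-\lambda_1/2},\qquad\nabla W_\e(x)=\pm\,x\,(\e^2+|x|^2)^{-(1+\lambda_3)/2}.
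\]
They satisfy \eqref{H-kernel} when $0<\lambda_1,\lambda_3\le d-1$. By Remark \ref{R-kernels}, they are in regime (R) if the potential is repulsive, and also if it is attractive with $\lambda_3<1$. Theorem \ref{T-main} then gives the following statement.

\begin{corollary}[Singular C-S model]\label{C-CS}
For these kernels, let $f_0$ satisfy \eqref{H-data} and let $f$ solve \eqref{kinetic} on $[0,T]$ with the bound \eqref{H-solution}. Let $\e_N>0$ tend to zero at an arbitrary rate, and let $\sigma_N\to\bar\sigma\ge0$. Assume that
\[
\sigma_NN^{\frac1{d-1}}\to\infty\quad\text{if }d\ge3,\qquad\frac{\sigma_NN}{\log N}\to\infty\quad\text{if }d=2.
\]
Then the left-hand side of \eqref{main} tends to zero.
\end{corollary}

In particular, the number of agents and the range of the interactions can be sent to their limits together, with no relation between them. The case $\bar\sigma=0$ yields the noiseless singular kinetic equation.

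\begin{remark}[Scope of the method]
The lower bound on $\sigma$ comes from Lemma \ref{L-cavity}. Under a Coulomb force, the closest encounter of a typical agent takes place at distance $\ell$ and already costs an entropy of order $\chi$ when $d\geq3$. A much weaker bath would therefore require a different comparison. We have also kept the internal variable of \cite{KPS21} constant, since that variable is not subject to noise and its interactions cannot be removed by a change of measure.
\end{remark}

\appendix

\section{Kernel estimates and a law of large numbers}\label{app}

\begin{lemma}\label{L-kernel}
Under \eqref{H-kernel}, for all $\e\in[0,1]$ and $x,y\in\bbr^d$,
\[
\|k_\e\|_*\lesssim1,\qquad\|k_\e-k_0\|_*\lesssim\omega(\e),\qquad\|k_\e(\cdot-x)-k_\e(\cdot-y)\|_*\lesssim\omega(|x-y|).
\]
\end{lemma}

\begin{proof}
For the first bound, use the $L^1$ norm on the unit ball and the $L^\infty$ norm outside it. For the third, we may assume that $s=|x-y|\le1/2$. On the ball $B(x,2s)$, each of the two terms has $L^1$ norm at most $Cs$. At points $u$ outside this ball, their difference is at most $Cs(1+|u-x|^{-d})$. This has $L^1$ norm at most $C\omega(s)$ on $B(x,1)\setminus B(x,2s)$, and it is at most $Cs$ outside $B(x,1)$. The second bound is proved in the same way, splitting at radii $\e$ and $1$.
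\end{proof}

\begin{lemma}\label{L-LLN}
Let $N_0\le n\le N$ and $t\le T$, and let $\bar\mu_n$ be the empirical measure of $\bar Z_1(t),\ldots,\bar Z_n(t)$. Then
\begin{equation}\label{dBL}
\E\,d_{BL}(\bar\mu_n,f(t))\lesssim N^{-c}.
\end{equation}
Moreover, the fields in the proof of Corollary \ref{C-field} satisfy $\E\|(\bar\lambda_n,\bar J_n)(t)-(\lambda,J)(t)\|_*\lesssim\delta^c$.
\end{lemma}

\begin{proof}
By \eqref{H-data} and \eqref{Vbar}, $f(t)$ has a bounded first moment. For $A\geq1$, cover the ball of radius $A$ in $\bbr^{2d}$ by $O(A^{4d})$ disjoint cubes of side $1/A$. Estimating the variance of the mass of each cube gives
\[
\E\,d_{BL}(\bar\mu_n,f(t))\lesssim A^{-1}+(A^{4d}/n)^{1/2}.
\]
Choosing $A=n^{1/(4d+2)}$ proves \eqref{dBL}.

For the second claim, replacing the factor $1/N$ by $1/n$ in $(\bar\lambda_n,\bar J_n)$, and $k_0$ by $k_\e$ in $(\lambda,J)$, costs at most $C(N^{-1/2}+\omega(\e))$ by Lemma \ref{L-kernel}. Let $r\in(0,1)$. With a smooth cut-off, split $k_\e$ into a part supported in $B(0,2r)$ and a remainder. The first part has $L^1$ norm at most $Cr$, so it contributes at most $Cr$. The remainder is bounded by $Cr^{1-d}$ and has Lipschitz constant at most $Cr^{-d}$. In its contribution, replace the factor $v$ by $v/\max(1,r|v|)$. By \eqref{Vbar}, this costs at most $Cr$ in expectation, in the $L^\infty$ norm. What is left is bounded, uniformly in $x$, by $Cr^{-d-1}d_{BL}(\bar\mu_n,f(t))$. By \eqref{dBL} and $1/N\lesssim\delta$, it suffices to take for $r$ a small power of $\delta$.
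\end{proof}

\end{document}
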